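\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem~\ref{thm:subgroups}}
\newtheorem*{thmB}{Theorem~\ref{thm:centralizers}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\mathsf d}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Cocompact cubulation of hyperbolic subgroups]{Cocompact cubulation of hyperbolic subgroups of right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every hyperbolic subgroup of a right-angled Artin group without $F_2\times F_2$ is virtually compact special, however distorted it may be. The same holds for hyperbolic subgroups of virtually compact special groups without $F_2\times\Z$. For these subgroups, this answers a question of Jankiewicz and Wise. The main ingredient is a theorem confining the convex hull of a Dunwoody track to within boundedly many syllables of its hyperplane.
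\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{cocompactly cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. It is \emph{virtually compact special} if it has a finite index subgroup that is the fundamental group of a compact special cube complex \cite{HW08}. A subgroup of a cocompactly cubulated group still acts properly, but cocompactness can be lost for good. The cubical flat torus theorem of Wise and Woodhouse \cite{WW17} detects this loss from the way that abelian subgroups intersect.

Hyperbolic groups have no flats, and one would like to know whether any obstruction remains for them. Jankiewicz and Wise ask whether a hyperbolic group that acts freely on a CAT(0) cube complex also acts freely and cocompactly on one, and they note that this is open even for finite dimensional complexes \cite[Problem~1]{JW}. The question matters because Agol's theorem \cite{Ago13}, and with it the separability of quasiconvex subgroups, requires a cocompact action.

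Our goal is the following:

\begin{thmA}
Let $\Lambda$ be one of the following:
\begin{enumerate}
\item a right-angled Artin group that does not contain $F_2\times F_2$;
\item a virtually compact special group that does not contain $F_2\times \Z$.
\end{enumerate}
Then every hyperbolic subgroup of $\Lambda$ is virtually compact special and cocompactly cubulated.
\end{thmA}

There is no hypothesis on the dimension of $\Lambda$ or on the distortion of the subgroup. Earlier results apply to quasiconvex subgroups of cubulated hyperbolic groups \cite{Hag08,SW15}, to groups acting on $2$-dimensional complexes \cite[Cor~3.6]{BL16}, and to locally quasiconvex groups (see \cite[Sec~6.2]{GGT}). The difficulty in general is that a hyperbolic subgroup can meet a hyperplane stabilizer in an infinitely generated group, or in a distorted normal subgroup as in Example~\ref{exmp:fiber}. The given hyperplanes cannot then serve as the walls of a cocompact cubulation, and new walls must be built.

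Hyperbolicity cannot be omitted from either case. Example~\ref{exmp:trefoil} shows that a group which fails to be cocompactly cubulated because of the cubical flat torus theorem already occurs in case~(1).

We also obtain a result that holds in every right-angled Artin group:

\begin{thmB}
Let $G$ be a hyperbolic subgroup of a right-angled Artin group $A$. Suppose that each nonabelian subgroup of $G$ has abelian centralizer in $A$. Then $G$ is virtually compact special.
\end{thmB}

Both theorems are cases of Theorem~\ref{thm:main}. We do not settle the question of Jankiewicz and Wise in general, and our method leaves the following open:

\begin{prob}
Is every hyperbolic subgroup of a right-angled Artin group virtually compact special? Is this at least true for hyperbolic subgroups of all virtually compact special groups without $F_2\times F_2$?
\end{prob}

The proof plays two growth rates against each other. Following Dunwoody \cite{Dun85} and Beeker--Lazarovich \cite{BL16}, we pull hyperplanes back to connected tracks in a Cayley complex of the subgroup $G$. Near a point of the convex hull of a track that is far from the track, the hull grows exponentially. This is the divergence property behind the fact that subexponentially distorted subgroups of hyperbolic groups are quasiconvex \cite[Prop~2.6]{Kap01}. On the other hand, few elements of $G$ can be written with few syllables. So the hull stays within boundedly many syllables of the hyperplane. We then reduce exponents modulo a large integer, in the spirit of Dehn filling, and thereby thicken each track to a quasiconvex subgroup. The resulting cube complex has free vertex stabilizers, and a theorem of Groves and Manning \cite{GM23} finishes the proof.

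Section~\ref{sec:pencils} contains the counting lemma. Section~\ref{sec:hull} bounds the hull of a track. The quasiconvex subgroups are built in Section~\ref{sec:cores}, and the cube complex in Section~\ref{sec:cubulation}. The two theorems above and the examples are in Section~\ref{sec:applications}.

\section{Pencils and a counting lemma}\label{sec:pencils}

Let $\Gamma$ be a finite simplicial graph with vertex set $V$, and let $d$ be the largest size of a clique. For $m\in\{2,3,\dots,\infty\}$, let $A_m$ be the graph product over $\Gamma$ of copies of $\Z/m$, where $\Z/\infty=\Z$. Thus $A=A_\infty$ is the right-angled Artin group of $\Gamma$. A bar denotes the image under $A\to A_m$. The word length of $g\in A$ with respect to $V$ is $|g|$. Note that $|g^i|\geq |i|$ when $g\neq1$.

A \emph{syllable} is a nontrivial power of a generator. A product of syllables is \emph{reduced} if no shuffling of commuting syllables brings two powers of the same generator together. Each element of $A_m$ is represented by a reduced word, which is unique up to shuffling \cite{Gre90}. A reduced word for $x^{-1}y$ traces a \emph{reduced path} from $x$ to $y$.

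A \emph{pencil} $q$ of $A_m$ consists of a \emph{label} $v\in V$ and a \emph{carrier} $N(q)$, which is a left coset of $\langle \st(v)\rangle$. There is a function $t_q\colon A_m\to\Z/m$, unique up to an additive constant, with $t_q(xv)=t_q(x)+1$ for $x\in N(q)$, and $t_q(xu)=t_q(x)$ for all other pairs $(x,u)\in A_m\times V$. Its level sets are the \emph{sectors} of $q$. We say $q$ \emph{separates} two sets if they lie in two distinct sectors.

When $m=\infty$, a pencil is the family of hyperplanes crossing a line $x\langle v\rangle$ in the universal cover of the Salvetti complex. In general, pencils are the hyperplanes of the quasi-median graph of $A_m$. We refer to \cite[Sec~2 and~8]{Gen17} for the following standard facts.

\begin{enumerate}
\item[(P1)] The pencils separating $x$ from $y$ correspond bijectively to the syllables of a reduced path from $x$ to $y$. A syllable $v^k$ read at $z$ corresponds to the pencil with label $v$ and carrier $z\langle\st(v)\rangle$. A sector contains all reduced paths between its points.
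\item[(P2)] Distinct pencils $q,q'$ \emph{cross} if $t_q$ is nonconstant on $N(q')$. This occurs exactly when their labels are adjacent and their carriers meet.
\item[(P3)] The pencils separating $x$ from $y$ are partially ordered, with $q<q'$ if $q$ precedes $q'$ on every reduced path from $x$ to $y$. Every linear extension is realized by a reduced path, and two of these pencils are incomparable exactly when they cross. If $q<q'$, then the sector of $q$ containing $y$ contains $N(q')$, as well as every sector of $q'$ that does not contain $x$.
\item[(P4)] For each point $x$ and pencil $w$, there is a \emph{gate} in $N(w)$ that lies on a reduced path from $x$ to any given point of $N(w)$. The pencils separating $x$ from its gate are those separating $x$ from $N(w)$.
\end{enumerate}

Let $\mathcal S(x,w)$ be the set of pencils separating $x$ from $N(w)$, ordered starting from $N(w)$. Let $\|x\|_w$ be its cardinality, which is the least number of syllables needed to go from $x$ to $N(w)$. Let the \emph{height} $\hgt_w(x)$ be the length of a longest chain in $\mathcal S(x,w)$. Antichains have at most $d$ elements, so
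\[\hgt_w(x)\leq \|x\|_w\leq d\cdot\hgt_w(x).\]
Both quantities change by at most $1$ when $x$ is multiplied on the right by a syllable.

If $k\in\mathcal S(x,w)$, then the pencils preceding $k$ are those separating $N(k)$ from $N(w)$. So the length of a longest chain ending at $k$ does not depend on $x$, and we denote it by $\hgt_w(k)$. We set $\hgt_w(k)=0$ if $k$ equals or crosses $w$.

Each pencil $k$ of $A$ maps to a pencil $\bar k$ of $A_m$. If $|x^{-1}y|<m$, then a reduced word for $x^{-1}y$ remains reduced in $A_m$.

\medskip
The following notation is fixed until Section~\ref{sec:applications}. Let $X\subset A$ be the vertex set of a convex subcomplex of the universal cover of the Salvetti complex, with $1\in X$. Let $\Lambda\leqslant A$ stabilize $X$ with $\nu<\infty$ orbits. Let $G\leqslant\Lambda$ be a hyperbolic group, so that $G\subset X$. Fix a finite presentation of $G$. Let $\Upsilon$ be its Cayley graph, with metric $\dist$, and let $\ell\geq1$ be an upper bound on $|s|$ for the generators $s$.

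For a word $u$, let $\lk(u)$ be the set of vertices adjacent to every letter of $u$. A \emph{chain} in a reduced word is a chain for the order in (P3).

\begin{defn}\label{defn:tame}
The group $G$ is \emph{$n$-tame in $X$} if the following holds. Whenever $y\in X$, and $u$ is a reduced word with $yu\in X$ that contains a chain of $n$ syllables, the group $G\cap y\langle\lk(u)\rangle y^{-1}$ is cyclic (possibly trivial).
\end{defn}

We assume from now on that $G$ is $n$-tame in $X$, with $n\geq1$. We call $m$ \emph{admissible} if $m=\infty$ or $m$ is a multiple of $\nu!$.

\begin{lem}\label{lem:lift}
Let $m$ be admissible and let $y,z\in X$. There is a reduced word $u$ in $A$ with $yu\in X$ that remains reduced in $A_m$ and represents $\bar y^{-1}\bar z$.
\end{lem}

\begin{proof}
Assume $m<\infty$. Among the points $z'\in X$ with $\bar z'=\bar z$, choose one for which a reduced word $u$ for $y^{-1}z'$ has the fewest syllables. It suffices to show that no exponent in $u$ is divisible by $m$.

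Suppose $u=u_1v^ku_2$ with $m\mid k$, and let $x=yu_1$. The segment from $x$ to $xv^k$ lies in $X$ and has length at least $\nu$. So two of its first $\nu+1$ vertices lie in the same $\Lambda$-orbit, and $xv^jx^{-1}\in\Lambda$ for some $1\leq j\leq\nu$. Hence $\lambda=xv^kx^{-1}\in\Lambda$, and $\bar\lambda=1$. Then $\lambda^{-1}z'=yu_1u_2\in X$ contradicts the choice of $z'$.
\end{proof}

The number of sequences of at most $j$ syllables of $A$ with total length at most $s$ is
\[P(j,s)=\sum_{i\leq j}(2|V|)^i\binom si .\]
This is a polynomial in $s$ for fixed $j$. Moreover $P(j,s)\leq(2e|V|s/j)^j$ for $1\leq j\leq s$.

\begin{lem}[Counting]\label{lem:count}
Let $m$ be admissible, and let $w$ be a pencil of $A_m$ whose carrier meets $\bar X$. Let $U\subset G$ have diameter at most $t$ in $\Upsilon$, where $\ell t<m$. Suppose that $\|\bar x\|_w\leq j$ for all $x\in U$, and that there is a chain of $n$ pencils each separating $\bar U$ from $N(w)$. Then
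\[|U|\leq(2j+1)(2\ell t+1)\,P(2j,\ell t).\]
\end{lem}

\begin{proof}
Fix $p\in U$ and let $x\in U$. A reduced word for $p^{-1}x$ has length at most $\ell t$, so it remains reduced in $A_m$. Call one of its syllables \emph{inner} if its pencil in $A_m$ equals or crosses $w$, and \emph{outer} otherwise. The pencil of an outer syllable separates $\bar p$ or $\bar x$ from $N(w)$, so there are at most $2j$ outer syllables.

Suppose $k_1<k<k_2$ with $k_1,k_2$ inner. Then $k$ separates $N(k_1)$ from $N(k_2)$, and both of these meet $N(w)$. So $k$ is inner. We can therefore shuffle the word to obtain
\[p^{-1}x=b\,c\,b',\]
where $c$ consists of the inner syllables. There are at most $(2j+1)P(2j,\ell t)$ possibilities for the pair $(b,b')$. We show that each pair arises from at most $2\ell t+1$ points $x$.

Let $y=pb$, which lies in $X$ by convexity. Apply Lemma~\ref{lem:lift} to $y$ and a point of $X$ whose image lies in $N(w)$. By (P4), the resulting word can be shuffled to begin with a word $u$ whose syllables correspond to $\mathcal S(\bar y,w)$. Then $yu\in X$ by convexity, and $\lk(u)$ depends only on $y$. Since $\bar y$ lies on a reduced path from $\bar p$ to $\bar x$, the given chain lies in $\mathcal S(\bar y,w)$. Tameness shows that $G\cap y\langle\lk(u)\rangle y^{-1}=\langle h\rangle$ for some $h$.

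Let $k\in\mathcal S(\bar y,w)$ and let $k'$ be the pencil of a syllable of $c$. Since $k$ is not inner, the path from $\bar y$ to $\bar y\bar c$ stays in one sector of $k$. The carrier $N(k')$ meets this path and also meets $N(w)$, so $k$ crosses $k'$. Thus $c\in\langle\lk(u)\rangle$.

If $x'\in U$ gives the same pair $(b,b')$, it follows that $x'x^{-1}\in\langle h\rangle$. Either $x'=x$, or $x'=h^ix$ with $h\neq1$ and $|i|\leq|x^{-1}x'|\leq\ell t$.
\end{proof}

\section{The hull of a track}\label{sec:hull}

Choose an integer $\delta\geq1$ such that in each geodesic triangle of $\Upsilon$, possibly with ideal corners, every vertex on one side is within $\delta$ of a vertex on another side. Choose $a>0$ small enough that $\partial G$ has visual metrics with parameter $a$, and that Gromov products satisfy
\begin{equation}\label{eq:chain}
e^{-a(z_0|z_N)_p}\leq2\sum_{i=1}^Ne^{-a(z_{i-1}|z_i)_p}
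\end{equation}
for all $N\geq1$ and all vertices $p,z_0,\dots,z_N$. See \cite[III.H.3.21]{BH99} and its proof. Let $c_0=1/(2+2e^a)$. We use exponential divergence in the following form.

\begin{lem}\label{lem:divergence}
Let $\sigma$ be a finite edge path in $\Upsilon$, and let $p$ be a vertex on a geodesic between two vertices of $\sigma$. Suppose that each vertex of $\sigma$ is joined to $p$ by a geodesic meeting $F\subset G$. Then $\sum_{x\in F}e^{-a\dist(p,x)}\geq c_0$.
\end{lem}

\begin{proof}
Passing to a subpath, we may assume that $p$ lies on a geodesic between the endpoints of $\sigma$, and that these are distinct, since otherwise $p\in F$. For each vertex $z$ of $\sigma$, choose $x(z)\in F$ on a geodesic from $p$ to $z$. If $x(z')=x(z)$, then $(z|z')_p\geq\dist(p,x(z))$. If $z'$ is adjacent to $z$, then $(z|z')_p\geq\dist(p,x(z))-1$.

Starting from the initial vertex of $\sigma$, jump to the last vertex having the same value of $x(\cdot)$, advance one edge, and repeat. Each element of $F$ is used at most once. Applying \eqref{eq:chain} to this sequence gives $1\leq2(1+e^a)\sum_{x\in F}e^{-a\dist(p,x)}$.
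\end{proof}

The next theorem is the crux of the paper.

\begin{thm}\label{thm:hull}
For each $r_0$ there exists $D_0$ with the following property. Let $w$ be a pencil of $A$ whose carrier meets $X$. Let $\sigma$ be a finite edge path in $\Upsilon$ with $\|z\|_w\leq r_0$ for all its vertices $z$. Then $\|p\|_w\leq D_0$ for each vertex $p$ on a geodesic between two vertices of $\sigma$.
\end{thm}

\begin{proof}
We may assume that $r_0$ is an integer with $r_0\geq n$. Fix an integer $K\geq2$ with
\begin{equation}\label{eq:K}
(e|V|\ell K)^4<e^{aK}.
\end{equation}
Let $T$ be the finite set of vertices on geodesics between vertices of $\sigma$. Choose $p\in T$ maximizing $D=\|p\|_w$. We derive a contradiction when $D$ exceeds a constant independent of $w$ and $\sigma$.

A vertex $x$ on a geodesic from $p$ to $\sigma$ lies within $\delta$ of $T$. Hence $\|x\|_w\leq D+\ell\delta\leq2D$. Let $q_1<\dots<q_N$ be a longest chain in $\mathcal S(p,w)$, so $D/d\leq N\leq D$. By (P3), a point in the same sector of $q_i$ as $p$ is in the same sector of $q_h$ as $p$ for all $h<i$.

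Let $z$ be a vertex of $\sigma$, and let $p=x_0,x_1,\dots$ be a geodesic from $p$ to $z$. For $i>r_0$, the pencil $q_i$ separates $p$ from $z$, since otherwise $\|z\|_w\geq i$. Let $s_i$ be the least index such that $q_i$ separates $p$ from $x_{s_i}$. Then $s_i$ is a nonincreasing function of $i$. As all of $q_i,\dots,q_N$ separate $p$ from $x_{s_i}$, we have $\ell s_i>N-i$. We now mark one vertex on this geodesic.

\emph{Slow case: $s_{r_0+1}>KD$.} Mark $x_{KD}$. Let $U$ be the set of vertices marked in this way as $z$ varies. It has diameter at most $2KD$, and each of $q_1,\dots,q_n$ separates it from $N(w)$. Lemma~\ref{lem:count} with $m=\infty$ and $j=2D$ gives
\[\sum_{x\in U}e^{-a\dist(p,x)}\leq(4D+1)(4\ell KD+1)\,(e|V|\ell K)^{4D}\,e^{-aKD}.\]
By \eqref{eq:K}, this tends to $0$ as $D\to\infty$.

\emph{Fast case: $s_{r_0+1}\leq KD$.} Consider the indices $i=r_0+1,\ r_0+1+n,\dots$ with $i+n\leq N/2$. For large $D$ there are at least $D/(3dn)$ of them, and the differences $s_i-s_{i+n}$ sum to at most $KD$. So $s_i-s_{i+n}\leq3dnK$ for one of these $i$. Mark $x=x_{s_{i+n}-1}$, and let $U_i$ be the set of vertices marked in this way with index $i$.

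The vertex $x$ lies in the same sectors of $q_{i+1},\dots,q_{i+n}$ as $p$, so these $n$ pencils separate $U_i$ from $N(q_i)$. The edge from $x_{s_i-1}$ to $x_{s_i}$ changes $t_{q_i}$. So $N(q_i)$ meets $X$ within $\ell$ letters of $x_{s_i}$, and
\[\|x\|_{q_i}\leq\ell(3dnK+2),\qquad \frac{D}{2d\ell}-1\leq\dist(p,x)\leq KD.\]
The first bound is independent of $D$. Lemma~\ref{lem:count}, applied to the pencil $q_i$, therefore bounds $|U_i|$ by a polynomial in $D$. There are at most $D$ indices $i$. Hence the sum of $e^{-a\dist(p,x)}$ over all vertices marked in the fast case also tends to $0$ as $D\to\infty$.

For large $D$, the set of all marked vertices contradicts Lemma~\ref{lem:divergence}.
\end{proof}

We apply Theorem~\ref{thm:hull} to tracks. An edge of $\Upsilon$ is \emph{cut} by a pencil $q$ of $A$ if $q$ separates its endpoints. Declare two edges cut by $q$ to be equivalent if they lie on the boundary of a common $2$-cell of the Cayley complex, and take the transitive closure. A \emph{track} of $q$ is an equivalence class, remembered together with $q$. The \emph{vertices} of a track are the endpoints of its edges. Each edge lies in at most $\ell$ tracks, so there are finitely many $G$-orbits of tracks.

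The Cayley complex is simply connected. So for each track $\alpha$ of $q$ there is a function $t_\alpha\colon G\to\Z$, unique up to a constant, that changes as $t_q$ does along the edges of $\alpha$, and is constant along all other edges. For a pencil $u$ of $A_m$ and $x,y\in G$, we have
\begin{equation}\label{eq:sum}
t_u(\bar y)-t_u(\bar x)\equiv\sum_\alpha\big(t_\alpha(y)-t_\alpha(x)\big)\pmod m,
\end{equation}
where $\alpha$ ranges over the tracks of all pencils $q$ with $\bar q=u$.

Let $\rho$ bound the lengths of the relators, and fix $r_0=\ell(\rho+1)$. Any two vertices of a track of $q$ are joined along boundaries of $2$-cells by a path on which $\|\cdot\|_q\leq r_0$. Fix the corresponding integer $D_0$ from Theorem~\ref{thm:hull}.

\begin{cor}\label{cor:track}
Let $\alpha$ be a track of $q$. Let $p$ be a vertex on a geodesic of $\Upsilon$ from $x$ to $y$, and suppose $t_\alpha(x)=t_\alpha(y)\neq t_\alpha(p)$. Then $\|p\|_q\leq D_0$.
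\end{cor}

\begin{proof}
The geodesic contains an edge of $\alpha$ on each side of $p$.
\end{proof}

\section{Quasiconvex cores}\label{sec:cores}

The goal of this section is Proposition~\ref{prop:core}, which places each track in a set stabilized cocompactly by a quasiconvex subgroup.

We first fix some constants. Let
\begin{align*}
r&=\max\{r_0,\ D_0+n\},& D_1&=r+1+D_0,\\
D_2&=2(D_1+\ell\delta)+3,& D_3&=dD_2+4\ell\delta.
\end{align*}
Let $\beta$ be the number of vertices in a ball of radius $3\delta$ in $\Upsilon$. Choose an integer $L$ so large that, with $j=dD_1$ and $t=2(L+3\delta)$,
\begin{equation}\label{eq:L}
\beta\,(2j+1)(2\ell t+1)\,P(2j,\ell t)\,e^{-aL}<c_0.
\end{equation}
Finally, choose a finite admissible $m$ so large that
\begin{equation}\label{eq:m}
m>2\ell(L+3\delta)\qquad\text{and}\qquad P(D_3,m)<e^{a\lfloor(m-1)/\ell\rfloor}.
\end{equation}
Both choices are possible since $P$ is polynomial in its second variable. The point is that $D_0$ was obtained in $A$, so none of the earlier constants depends on $m$.

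Let $w$ be a pencil of $A_m$ whose carrier meets $\bar X$. A track of a pencil $k$ is \emph{$w$-high} if $\hgt_w(\bar k)>r$. Declare two elements of $G$ equivalent if each $t_\alpha$ with $\alpha$ $w$-high takes the same value on them. A \emph{$w$-region} is an equivalence class containing some $z$ with $\hgt_w(\bar z)\leq r$. For a $w$-region $Z$, let $\Omega=\Omega(Z)$ be the set of vertices on geodesics between points of $Z$. Geodesics between points of $\Omega$ stay within $2\delta$ of $\Omega$.

\begin{lem}\label{lem:region}
Let $Z$ be a $w$-region and let $p\in\Omega(Z)$.
\begin{enumerate}
\item If $\alpha$ is a $w$-high track of $k$ and $t_\alpha(p)\neq t_\alpha(Z)$, then $\|\bar p\|_{\bar k}\leq D_0$.
\item $\hgt_w(\bar p)\leq D_1$.
\item Each element of $G$ lies in $\Omega(Z)\cap Z$ for only finitely many pairs $(w,Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim follows from Corollary~\ref{cor:track}, since $\|\bar p\|_{\bar k}\leq\|p\|_k$.

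For the second, let $u_1<\dots<u_N$ be a chain in $\mathcal S(\bar p,w)$ with $N>r$, and let $u=u_{r+1}$. Choose $z\in Z$ with $\hgt_w(\bar z)\leq r$. As $\hgt_w(u)>r$, the pencil $u$ does not separate $\bar z$ from $N(w)$, so $t_u(\bar p)\neq t_u(\bar z)$. By \eqref{eq:sum} there is a track $\alpha$ of a pencil mapping to $u$ with $t_\alpha(p)\neq t_\alpha(z)$. Thus $\|\bar p\|_u\leq D_0$. Since $u_{r+2},\dots,u_N$ separate $\bar p$ from $N(u)$, we obtain $N\leq r+1+D_0$.

For the third, note that $A_m$ has finitely many syllables. So for a given $g\in G$, only finitely many $w$ satisfy $\|\bar g\|_w\leq dD_1$. For each of them, $g$ lies in at most one $w$-region.
\end{proof}

The stabilizer of $Z$ need not act cocompactly on $\Omega$. However, the part of $\Omega$ that is far from $Z$ is thin, in the following sense.

\begin{lem}\label{lem:thin}
There is an integer $R$ such that the following holds for every $w$-region $Z$. Let $\sigma$ be a finite edge path whose vertices lie within $2\delta$ of $\Omega$. Let $p\in\Omega$ lie on a geodesic between two vertices of $\sigma$. If $\dist(p,Z)>R$, then $\dist(p,\sigma)\leq L$.
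\end{lem}

\begin{proof}
Let $B$ be the ball of radius $L+3\delta$ about $p$. We first choose $R$ so that $\dist(p,Z)>R$ implies:
\begin{equation}\label{eq:miss}
\text{there is a $w$-high track $\alpha$ such that $t_\alpha(Z)\notin t_\alpha(B)$.}
\end{equation}
Suppose \eqref{eq:miss} fails, and translate so that $p=1$. By Lemma~\ref{lem:region}(2), there are finitely many possibilities for $w$. For each $w$-high $\alpha$, the integer $t_\alpha(Z)-t_\alpha(1)$ has absolute value at most $\ell(L+3\delta)$, and it vanishes unless $\alpha$ is one of the finitely many tracks with an edge in $B$. These integers determine $Z$. So there are finitely many possibilities for $Z$, and we let $R$ be the largest resulting value of $\dist(1,Z)$.

Now suppose $\dist(p,Z)>R$. Let $\alpha$ be as in \eqref{eq:miss}, let $k$ be its pencil, and let $U=B\cap\Omega$. By Lemma~\ref{lem:region}, each $x\in U$ satisfies $\|\bar x\|_{\bar k}\leq D_0$ and $\|\bar x\|_w\leq dD_1$.

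Since $\hgt_w(\bar k)>r$, there is a chain $u_1<\dots<u_r$ of pencils separating $N(w)$ from $N(\bar k)$. If $u_i$ separates $\bar x$ from $N(\bar k)$, then so do $u_{i+1},\dots,u_r$, and therefore $i>r-D_0\geq n$. Hence each of $u_1,\dots,u_n$ separates $\bar U$ from $N(w)$. By \eqref{eq:m}, Lemma~\ref{lem:count} applies to $U$ with $j=dD_1$ and $t=2(L+3\delta)$.

Suppose $\dist(p,\sigma)>L$. Let $F$ consist of the vertices at distance $L$ from $p$ on geodesics from $p$ to $\sigma$. These geodesics stay within $3\delta$ of $\Omega$, so $F$ lies within $3\delta$ of $U$, and $|F|\leq\beta|U|$. Then \eqref{eq:L} contradicts Lemma~\ref{lem:divergence}.
\end{proof}

Let $Y$ be the set of points of $\Omega$ within $R+L+2\delta+1$ of $Z$, and let $L'=L+4\delta+1$. A \emph{core} of $Z$ is an equivalence class of $Y$, where points are equivalent if they are joined by a sequence in $Y$ with steps of length at most $L'$.

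\begin{prop}\label{prop:core}
Let $\alpha$ be a track of $q$, and let $w=\bar q$. There is a unique $w$-region $Z$, and a unique core $\tau$ of $Z$, such that the vertices of $\alpha$ lie in $Z\cap\tau$. The stabilizer $H$ of the triple $(w,Z,\tau)$ in $G$ is quasiconvex, and it has finitely many orbits on $\tau$.
\end{prop}

\begin{proof}
The vertices of $\alpha$ are joined by paths on which $\hgt_w\leq r_0\leq r$. Let $k$ cut an edge of such a path. As $m>\ell$, the pencil $\bar k$ separates the images of the endpoints of this edge, and so $\hgt_w(\bar k)\leq r$. These paths therefore lie in a single $w$-region $Z$. Since $Z\subset Y$, they also lie in a single core $\tau$.

Each core lies within a fixed distance of its region. By Lemma~\ref{lem:region}(3), each element of $G$ thus lies in $\tau'$ for only finitely many triples $(w',Z',\tau')$. As $G$ acts transitively on itself, $H$ has finitely many orbits on $\tau$.

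To prove quasiconvexity, it suffices to show that a geodesic $\gamma$ between points $z,z'\in Z\cap\tau$ stays within $L+L'$ of $\tau$. Join $z$ to $z'$ by a sequence in $\tau$ with steps of length at most $L'$, and let $\sigma$ be a concatenation of geodesics between its consecutive terms. Then $\sigma$ lies within $2\delta$ of $\Omega$ and within $L'/2$ of $\tau$.

Let $p$ be a vertex of $\gamma$, so $p\in\Omega$. If $\dist(p,Z)>R$, then Lemma~\ref{lem:thin} gives $\dist(p,\tau)\leq L+L'$.

Otherwise, let $\gamma'$ be the maximal subpath of $\gamma$ containing $p$ whose vertices are within $R$ of $Z$. It lies in a single core, and we claim that this core is $\tau$. This is clear if $\gamma'=\gamma$. If not, an endpoint $p'$ of $\gamma'$ is adjacent to a vertex $p''$ of $\gamma$ with $\dist(p'',Z)=R+1$. By Lemma~\ref{lem:thin}, $p''$ is within $L$ of a vertex of $\sigma$, and that vertex is within $2\delta$ of some $y\in\Omega$. Then $y\in Y$. Moreover $\dist(y,\tau)\leq2\delta+L'/2\leq L'$, so $y\in\tau$. Finally $\dist(p',y)\leq1+L+2\delta\leq L'$, so $p'\in\tau$.
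\end{proof}

\section{The cubulation}\label{sec:cubulation}

We use two published results. The first is Sageev's cocompactness theorem \cite[Thm~3.1]{Sag97}, which rests on the bounded packing of quasiconvex subgroups \cite{GMRS98}. The second combines Theorems~A and~D of \cite{GM23}, and extends the theorems of Agol \cite{Ago13} and Wise \cite{Wis21}.

\begin{prop}[Sageev]\label{prop:sageev}
A hyperbolic group acts cocompactly on the CAT(0) cube complex dual to finitely many orbits of walls associated to quasiconvex codimension-$1$ subgroups.
\end{prop}

\begin{prop}[Groves--Manning]\label{prop:GM}
Let a hyperbolic group $G$ act cocompactly on a CAT(0) cube complex with quasiconvex hyperplane stabilizers. Then the cell stabilizers are quasiconvex. If they are virtually compact special, then so is $G$.
\end{prop}

Let $\alpha,w,Z,\tau,H$ be as in Proposition~\ref{prop:core}. Each track in the orbit $H\alpha$ determines the same triple $(w,Z,\tau)$. So the sets $H\alpha$ partition the set of all tracks. Let $\chi\colon G\to\Z/m$ be the function, defined up to a constant by
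\[\chi(y)-\chi(x)\equiv\sum_{\alpha'\in H\alpha}\big(t_{\alpha'}(y)-t_{\alpha'}(x)\big)\pmod m.\]
It changes only along edges with both endpoints in $Z\cap\tau$. Each element of $H$ alters $\chi$ by a constant, so a finite index subgroup of $H$ preserves $\chi$.

A \emph{wall} is a partition of $G$ into a level set of some such $\chi$ and its complement, provided that both parts contain points arbitrarily far from $H$. The set of edges joining the two parts is nonempty, lies in $\tau$, and is invariant under a finite index subgroup of $H$. Hence the stabilizer of the wall is commensurable with $H$, and is a quasiconvex codimension-$1$ subgroup.

There are finitely many $G$-orbits of walls, and each edge crosses finitely many walls. Let $C$ be the dual CAT(0) cube complex. By Propositions~\ref{prop:sageev} and~\ref{prop:GM}, $G$ acts cocompactly on $C$ with quasiconvex cell stabilizers.

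\begin{lem}\label{lem:cut}
Let $\gamma$ be a bi-infinite geodesic in $\Upsilon$. Suppose $\gamma$ has vertices $x,y$ such that $\bar x$ and $\bar y$ are separated by a chain of $D_2$ pencils. Then the two ends of $\gamma$ have neighborhoods in $G\cup\partial G$ whose intersections with $G$ lie on opposite sides of a wall.
\end{lem}

\begin{proof}
Let $w$ be the middle pencil of the chain. Then $\hgt_w(\bar x)$ and $\hgt_w(\bar y)$ exceed $D_1+\ell\delta$. Since $t_w(\bar x)\neq t_w(\bar y)$, equation~\eqref{eq:sum} provides a track $\alpha$ of a pencil mapping to $w$ whose function $\chi$ has $\chi(x)\neq\chi(y)$. Let $Z,\tau,H$ be associated to $\alpha$. Then $\gamma$ contains a point $z\in Z$ between $x$ and $y$. By Lemma~\ref{lem:region}(2), both $x$ and $y$ are at distance more than $\delta$ from $\Omega(Z)$.

The subray of $\gamma$ beyond $y$ misses $Z$, since $y\notin\Omega(Z)$. So $\chi$ is constant on this ray. Its endpoint is not in $\partial H$, for otherwise it would be a limit of points $z_i\in Z$, and $y$ would lie within $\delta$ of a geodesic from $z$ to $z_i$ for large $i$. Hence geodesics between vertices close to this endpoint miss $\tau$, and $\chi$ equals $\chi(y)$ on a neighborhood of it. Likewise, $\chi$ equals $\chi(x)$ near the other end. The level set of $\chi$ containing $y$ gives the required wall.
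\end{proof}

\begin{lem}\label{lem:free}
The stabilizer $B$ of a vertex of $C$ is free.
\end{lem}

\begin{proof}
The group $B$ is quasiconvex and torsion-free. A torsion-free hyperbolic group with totally disconnected boundary is free (see \cite[Thm~8.1]{KB02}). So suppose that $\partial B\subset\partial G$ has a connected subset $\Xi$ containing distinct points $\xi,\eta$.

We claim that no geodesic $\gamma$ with both ends in $\partial B$ satisfies the hypothesis of Lemma~\ref{lem:cut}. Otherwise, let $U^-,U^+$ be the neighborhoods that it provides, and let $\mathfrak h$ be the side of the wall containing $U^+\cap G$. As $B$ is non-elementary, some $g\in B$ has its repelling point in $U^-$ and its attracting point in $U^+$. Then $g^i\mathfrak h\subsetneq\mathfrak h$ for large $i$. So $g$ has unbounded orbits in $C$, which is absurd. Thus for vertices $x,y$ on any such $\gamma$, the element $\bar x^{-1}\bar y$ has at most $dD_2$ syllables.

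Let $p$ be a vertex on a geodesic from $\xi$ to $\eta$. Each geodesic ray from $p$ to a point $\zeta\in\Xi$ lies within $2\delta$ of a geodesic with both ends in $\{\xi,\eta,\zeta\}$. So for vertices $x,y$ on this ray, $\bar x^{-1}\bar y$ has at most $D_3$ syllables.

Let $s=\lfloor(m-1)/\ell\rfloor$. If $\dist(x,y)=s$, then $|x^{-1}y|<m$, so $x^{-1}y$ has at most $D_3$ syllables in $A$ as well. There are at most $P(D_3,m)$ such elements. Therefore the rays from $p$ to $\Xi$ pass through at most $P(D_3,m)^i$ vertices at distance $is$ from $p$. The endpoints of the rays through one such vertex form a set of visual diameter $O(e^{-ais})$. By \eqref{eq:m}, the set $\Xi$ has $1$-dimensional Hausdorff measure zero. This is impossible for a connected metric space with more than one point.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Lambda$ be a subgroup of a right-angled Artin group that acts cocompactly on a convex subcomplex with vertex set $X\ni1$. Let $G\leqslant\Lambda$ be a hyperbolic group that is $n$-tame in $X$ for some $n$. Then $G$ is virtually compact special.
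\end{thm}

\begin{proof}
By Lemma~\ref{lem:free}, the cell stabilizers of $C$ are virtually free. They are finitely generated since they are quasiconvex, and so they are virtually compact special. Apply Proposition~\ref{prop:GM}.
\end{proof}

\section{Subgroups of special groups}\label{sec:applications}

We now verify tameness in the cases described in the introduction. Recall that a subgroup of a torsion-free hyperbolic group is cyclic or contains $F_2$.

\begin{thm}\label{thm:centralizers}
Let $G$ be a hyperbolic subgroup of a right-angled Artin group $A$. Suppose that each nonabelian subgroup of $G$ has abelian centralizer in $A$. Then $G$ is virtually compact special.
\end{thm}

\begin{proof}
Take $\Lambda=X=A$. A reduced word $u$ containing a chain of two syllables involves distinct nonadjacent generators $v,v'$. The nonabelian group $y\langle v,v'\rangle y^{-1}$ centralizes $G\cap y\langle\lk(u)\rangle y^{-1}$. So the latter group is abelian, and hence cyclic. Thus $G$ is $2$-tame, and Theorem~\ref{thm:main} applies.
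\end{proof}

\begin{thm}\label{thm:subgroups}
Let $\Lambda$ be one of the following:
\begin{enumerate}
\item a right-angled Artin group that does not contain $F_2\times F_2$;
\item a virtually compact special group that does not contain $F_2\times \Z$.
\end{enumerate}
Then every hyperbolic subgroup of $\Lambda$ is virtually compact special and cocompactly cubulated.
\end{thm}

\begin{proof}
Let $G\leqslant\Lambda$ be hyperbolic. In case~(1), the defining graph has no induced $4$-cycle. So the common neighbors of two nonadjacent vertices form a clique, and $\langle\lk(u)\rangle$ is abelian whenever $u$ contains a chain of two syllables. Hence $G$ is $2$-tame in $X=\Lambda$.

In case~(2), we pass to finite index subgroups of $\Lambda$ and $G$. By \cite{HW08}, we may then assume that $\Lambda$ lies in a right-angled Artin group and stabilizes a convex set $X\ni1$ with $\nu<\infty$ orbits. Let $y,yu\in X$, where $u$ is reduced and contains a chain of $\nu$ syllables. The edge path from $y$ to $yu$ has at least $\nu+1$ vertices, so some nontrivial $\lambda\in\Lambda$ carries one of them to another. The element $y^{-1}\lambda y$ is a word in the letters of $u$. Thus $\lambda$ and $G\cap y\langle\lk(u)\rangle y^{-1}$ generate their direct product in $\Lambda$. As $\Lambda$ does not contain $F_2\times\Z$, the second group is cyclic, and $G$ is $\nu$-tame.

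In both cases, $G$ is virtually compact special by Theorem~\ref{thm:main}. The hyperplanes of a cocompact cubulation of a finite index subgroup give quasiconvex walls separating each pair of points of $\partial G$. So $G$ itself is cocompactly cubulated, by the boundary criterion of \cite{BW12}.
\end{proof}

The first example shows why the hyperplanes themselves cannot be used as walls.

\begin{exmp}\label{exmp:fiber}
Let $\Gamma$ be the $1$-skeleton of the icosahedron, which has no induced $4$-cycle. The commutator subgroup of the right-angled dodecahedral reflection group embeds in the Artin group $A_\Gamma$. By \cite{Ago08}, it has a finite index subgroup $G$ with a homomorphism $\phi\colon G\to\Z$ whose kernel is a closed surface group.

Embed $G$ in $A_\Gamma\times\Z$ by $g\mapsto(g,\phi(g))$. This is the Artin group of the cone on $\Gamma$, which again has no induced $4$-cycle. Each hyperplane dual to the cone vertex has $G$-stabilizer $\ker\phi$, which is exponentially distorted and has limit set $\partial G$. In our construction, all of these hyperplanes belong to a single pencil whose carrier is the whole group.
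\end{exmp}

The second example shows that hyperbolicity is needed.

\begin{exmp}\label{exmp:trefoil}
Let $\Gamma$ consist of a triangle $x,y,z$ and three further vertices $r',s',t'$, adjacent to $\{x,y\}$, $\{y,z\}$ and $\{z,x\}$ respectively. This graph has no induced $4$-cycle. Let $G$ be the kernel of the homomorphism $A_\Gamma\to\Z$ sending each generator to $1$, a Bestvina--Brady group studied in \cite{PS07}. The group $A_\Gamma$ is a tree of four copies of $\Z^3$ amalgamated along copies of $\Z^2$, each of which surjects to $\Z$. Setting $a=xy^{-1}$, $b=yz^{-1}$, $r=r'x^{-1}$, $s=s'y^{-1}$ and $t=t'z^{-1}$, we obtain
\[G=\langle a,b,r,s,t\mid[a,b],[a,r],[b,s],[ab,t]\rangle.\]
This is the group of \cite[Example~4.5]{WW17}, where the cubical flat torus theorem is used to show that no finite index subgroup of $G$ is cocompactly cubulated.

Nor is it enough to assume that the subgroup is finitely presented and contains no $\Z^2$. Brady \cite{Bra99} found a cocompactly cubulated hyperbolic group with a finitely presented subgroup that is not of type $F_3$, and such a subgroup is not virtually cocompactly cubulated.
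\end{exmp}

\end{document}
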